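\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{examples}[thm]{Examples}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\uK}{\underline{\mathbf{K}}}
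\newcommand{\one}{\mathbf{1}}
\newcommand{\ts}{\mathfrak{Z}}
\newcommand{\lrar}{\longrightarrow}
\newcommand{\op}{\mathrm{op}}
\newcommand{\gp}{\mathrm{gp}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\CMon}{CMon}
\DeclareMathOperator{\Seg}{Seg}
\DeclareMathOperator{\Epi}{Epi}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator*{\colim}{colim}

\title{Semiadditive height and the $K$-theory of finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the free objects of higher semiadditivity under a bound on the height. The free higher commutative monoid of height at most $n$ on one generator is the space of $(n-1)$-finite spaces equipped with a map to the $K$-theory space of the prime fields, and the resulting $\infty$-category of decorated spans is universal for height at most $n$. This holds $p$-typically for all $n\geq 1$, and at all primes at once for $n\geq 2$. We then compute the unit of the universal stable $\infty$-semiadditive $\infty$-category of height one: it is the $p$-completion of $\Sph[x^{\pm1}]$, where $x$ is the cardinality of $BC_p$. As a consequence we classify the $\infty$-commutative monoid structures on all $p$-complete finite spectra.
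\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \textbf{cardinality} of a space is the first invariant that ambidexterity produces. In a semiadditive $\infty$-category one can add up finitely many copies of an identity map, and the result is multiplication by a natural number. In an $m$-semiadditive $\infty$-category, in the sense of Hopkins and Lurie \cite{HL}, the copies may be indexed by any $m$-finite space $A$, that is, an $m$-truncated space with finitely many components and finite homotopy groups. The result is a natural endomorphism $|A|$ of the identity functor. For rational vector spaces $|BC_p|=1/p$, while for $p$-adic complex $K$-theory $|BC_p|=1$.

Harpaz \cite{Har} showed that in general these operations satisfy only the evident laws: the $\infty$-category $\Span(\cS_m)$ of spans of $m$-finite spaces is the free $m$-semiadditive $\infty$-category on one object. Accordingly, the free \textbf{$m$-commutative monoid} on one generator is the space of all $m$-finite spaces. For $m=0$ this is the groupoid of finite sets. Its group completion is the sphere spectrum $\Sph$, the unit of the universal stable $\infty$-category, by the Barratt--Priddy--Quillen theorem.

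The principal examples satisfy one more condition. Following Carmeli, Schlank and Yanovski \cite{Height}, one says that the \textbf{height} at a prime $p$ is at most $n$ if $|B^nC_p|$ is invertible. Rational spectra have height $0$. The $\infty$-categories of $K(n)$-local and $T(n)$-local spectra, which are $\infty$-semiadditive by \cite{HL,Tele}, have height $n$, and categorification raises the height by one. There is a universal example of height at most $n$, and one would like to describe it as explicitly as Harpaz describes $\Span(\cS_m)$.

The stable form of this question has received the most attention. In \cite{Height} the authors construct the universal presentable, stable, $p$-local, $\infty$-semiadditive $\infty$-category of height $n$. They denote it by the Hebrew letter tsadi, and we will write $\ts_n$. One has $\ts_0=\Sp_{\mathbb Q}$, and it was at first conjectured that $\ts_n=\Sp_{T(n)}$. Yuan \cite{Sphere} disproved this by lifting the $p$-complete sphere to a commutative algebra in $\ts_1$. Subramanian \cite{Sub}, extending his work with Burklund \cite{BS}, has since lifted a large class of spectra, and Myers \cite{Myers} has studied power operations in a localization of $\ts_1$. These works construct objects of $\ts_1$, or impose further conditions on it. To our knowledge the unit of $\ts_n$, which plays the role of the sphere spectrum at height $n$, has not been identified for any $n\geq1$.

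To see what kind of answer to expect, let $V$ be a finite-dimensional $\FF_p$-vector space. At height at most $n$ the endomorphism $|B^nV|$ is invertible. It depends functorially on $V$, and it is multiplicative in short exact sequences by \cite[Theorem A]{Height}. The universal recipient of such an assignment is Quillen's $K$-theory of $\FF_p$. Our first theorem says that this accounts for all the relations that a bound on the height imposes.

We work in one of two settings. In the \textbf{$p$-typical case} $n\geq1$, all homotopy groups of the indexing spaces are $p$-groups, and we put $\bK=\Omega^\infty K(\FF_p)$. In the \textbf{integral case} $n\geq2$, all finite groups are allowed, the height is bounded at every prime, and we put $\bK=\Omega^\infty\bigoplus_pK(\FF_p)$.

\begin{thm}\label{t:intro-1}
The free $n$-commutative monoid of height at most $n$ on one generator is the space of $(n-1)$-finite spaces $Z$ equipped with a map $Z\to\bK$.

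Furthermore, there is an $\infty$-category $\Span^{\bK}_n$, whose objects are the $n$-finite spaces and whose morphisms from $A$ to $B$ are the $(n-1)$-truncated maps $Z\to A\times B$ decorated by a map $Z\to\bK$, with the following property. For every $n$-semiadditive $\infty$-category $\D$ of height at most $n$, evaluation at the point is an equivalence
$$\Fun^{\Seg}(\Span^{\bK}_n,\D)\stackrel{\simeq}{\lrar}\D .$$
Here the left hand side consists of the functors $F$ for which $\colim_AF(\ast)\to F(A)$ is an equivalence for all $A$.
\end{thm}

Thus a bound on the height replaces the top homotopy group of an $n$-finite space by a class in $K$-theory, and leaves the rest of the space free. In the $p$-typical case with $n=1$, the free object consists of finite sets labelled by points of $\Omega^\infty K(\FF_p)$. Combining this with Quillen's computation of $K(\FF_p)$ and the Segal conjecture, we obtain the Barratt--Priddy--Quillen theorem of height one.

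\begin{thm}\label{t:intro-2}
There is an equivalence of $\EE_\infty$-rings
$$\End(\one_{\ts_1})\simeq\Sph[x^{\pm1}]^\wedge_p$$
under which $x$ corresponds to $|BC_p|$. Here $\Sph[x^{\pm1}]$ is the spherical group ring of $\ZZ$.
\end{thm}

In particular the universal ring of height one is connective, and the cardinality of $BC_p$ is a free parameter, subject only to being a strict unit. That $|BC_2|$ is a strict unit of the $K(1)$-local sphere was observed by Schlank, see \cite{CY}. Yuan's sphere is the specialization $x=1$.

Knowing the unit allows us to pass from constructing higher commutative structures to classifying them. We show in \S\ref{s:finite} that an $\infty$-commutative monoid structure on a $p$-complete finite spectrum $X$ is the same thing as an automorphism of $X$. The same holds for all the spectra lifted in \cite{Sub}. The $\EE_\infty$-ring $\Sph_p$ has exactly $p-1$ multiplicative such structures.

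Let us indicate the proof of Theorem~\ref{t:intro-1}. Every map of $n$-finite spaces factors as a \textbf{gerbe}, a map with fibers of the form $B^nG$, followed by an $(n-1)$-truncated map. Transfers along maps of the second kind are adjoined freely. Transfers along gerbes are governed by an $\infty$-category of spans of Eilenberg--MacLane spaces, which receives a functor from Quillen's $Q$-construction. We filter by the order of $G$, and show that each stage differs from the corresponding stage of the $Q$-construction only through the spaces $B^{n+1}V$. These spaces are acyclic at height at most $n$.

The idea of inverting only one class of morphisms in the $Q$-construction is Yuan's \textbf{partial $K$-theory} \cite{Frob}, which he introduced for a different purpose. Our reduction to elementary abelian groups is a version of the familiar contraction of subgroup posets by the Frattini subgroup. The use of the Segal conjecture to verify the Segal condition comes from \cite{Sphere}. On homotopy categories, the decorations at $n=1$ are reminiscent of the degree functions in Knop's categories of relations \cite{Knop}. Harpaz's theorem has been generalized in another direction, to parametrized $\infty$-categories, in \cite{CLL}.

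Theorem~\ref{t:intro-1} covers every positive height, but we compute the \emph{stable} unit only at height one. Remark~\ref{r:higher} explains what the argument gives for $n\geq 2$.

\section{Preliminaries}

We use the language of $\infty$-categories as in \cite{HTT,HA}. Presheaves take values in spaces unless stated otherwise, and $B\D$ is the classifying space of an $\infty$-category $\D$.

Throughout, $P$ is a set of primes and $n$ is an integer. Either $P=\{p\}$ and $n\geq1$ (the $p$-typical case), or $P$ is the set of all primes and $n\geq2$ (the integral case). We write $\cS_m$ for the $\infty$-category of $m$-finite spaces whose homotopy groups have orders involving only primes from $P$. The terms ``$n$-finite'', ``$n$-semiadditive'' and ``$n$-commutative'' always refer to $\cS_n$.

For a finite group $G$, let $\ell(G)$ be the number of prime factors of its order, counted with multiplicity. Let $\V$ be the abelian category of finite direct sums of groups $C_p$ with $p\in P$. With $Q$ denoting Quillen's construction \cite{Q73}, we put
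$$\bK=\Omega BQ\V\simeq\Omega^\infty\bigoplus_{p\in P}K(\FF_p).$$

\subsection{Spans and higher commutative monoids}

Let $\X^\dagger\subseteq\X$ be a wide subcategory whose morphisms admit pullbacks along arbitrary morphisms and are stable under them. We write $\Span(\X,\X^\dagger)$ for the $\infty$-category whose morphisms from $A$ to $C$ are the spans $A\leftarrow Z\to C$ with left leg in $\X^\dagger$, see \cite{Bar} and \cite[\S2.1]{Har}. It contains $\X$. A presheaf on it has \textbf{restriction} maps along all morphisms of $\X$, and \textbf{transfer} maps along those of $\X^\dagger$. We abbreviate $\Span(\cS_n,\cS_n)$ to $\Span(\cS_n)$.

Suppose that $\X$ is a full subcategory of spaces containing the point. A functor $F$ on $\X$, or on an $\infty$-category of spans in $\X$, is \textbf{Segal} if for every $A\in\X$ the points of $A$ exhibit $F(A)$ as the colimit of the constant $A$-indexed diagram on $F(\ast)$. Dually, a presheaf $X$ is Segal if $X(A)\to X(\ast)^A$ is always an equivalence. This says that $X|_\X$ is right Kan extended from the point. Hence, for such an $X$ and any presheaf $F$ on $\X$,
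\begin{equation}\label{e:segal}
\Map(F,X|_\X)\simeq\Map(F(\ast),X(\ast)).
\end{equation}
A map of Segal presheaves is an equivalence as soon as it is one at the point. Let $\CMon_n$ be the $\infty$-category of Segal presheaves on $\Span(\cS_n)$. Its objects are the $n$-commutative monoids.

\begin{thm}[{\cite[Theorem 4.1 and \S5.2]{Har}}]\label{t:harpaz}
Let $\D$ be an $n$-semiadditive $\infty$-category.
\begin{enumerate}
\item Evaluation at the point is an equivalence $\Fun^{\Seg}(\Span(\cS_n),\D)\to\D$.
\item $\CMon_n$ is $n$-semiadditive, and every functor from $\D$ to spaces which preserves $\cS_n$-indexed limits lifts uniquely to such a functor $\D\to\CMon_n$.
\item $\CMon_n$ is an idempotent algebra in presentable $\infty$-categories, whose modules are the $n$-semiadditive ones.
\end{enumerate}
\end{thm}

In (1) we have used that the Segal functors are those which preserve $\cS_n$-indexed colimits \cite[Lemma 2.11 and Corollary 2.16]{Har}. For the $p$-typical form of the theorem see \cite[\S2]{CY} and \cite[\S2]{Sphere}.

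We will need a formula for adjoining transfers freely.

\begin{lem}\label{l:kan}
Let $\E,\N\subseteq\F$ be wide subcategories of $\X$ as above. Suppose that every morphism of $\F$ factors, up to a contractible choice, as a morphism of $\E$ followed by a morphism of $\N$. Let $j:\Span(\X,\E)\to\Span(\X,\F)$ be the inclusion. Then for every presheaf $X$ on the source, the transfers induce an equivalence
$$\colim_{Z\to A}X(Z)\stackrel{\simeq}{\lrar}(j_!X)(A).$$
Here $j_!$ is left Kan extension, and the colimit is over the $\infty$-groupoid of morphisms of $\N$ with target $A$.
\end{lem}
\begin{proof}
Composition with the spans $A\leftarrow Z=Z$ gives a map
$$\colim_{Z\to A}\Map_{\Span(\X,\E)}(Z,C)\lrar\Map_{\Span(\X,\F)}(A,C),$$
natural in $C\in\Span(\X,\E)$. It is an equivalence because the left leg of a span factors uniquely. The space $(j_!X)(A)$ is the coend of $X$ with the right hand side, so the claim follows from the Yoneda lemma.
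\end{proof}

\subsection{Height}

The Cartesian product of spaces makes $\Span(\cS_n)$ symmetric monoidal. Multiplication by the span $\ast\leftarrow A\to\ast$ is a natural endomorphism of its identity functor. It induces the cardinality $|A|$ on every presheaf on $\Span(\cS_n)$ and, through Theorem~\ref{t:harpaz}(1), on every object of an $n$-semiadditive $\infty$-category. We have $|A\times B|=|A||B|$. We write $\xi_p$ for the span $\ast\leftarrow B^nC_p\to\ast$, and $x_p=|B^nC_p|$.

\begin{define}[\cite{Height}]
An $n$-semiadditive $\infty$-category, or an object of it, has \textbf{height at most $n$} if $x_p$ is invertible on it for every $p\in P$. We let $\M_n\subseteq\CMon_n$ be the full subcategory of objects of height at most $n$.
\end{define}

The $\infty$-category $\M_n$ is the localization of $\CMon_n$ which inverts a set of endomorphisms of the unit. It is therefore again an idempotent algebra, and its modules are the presentable $n$-semiadditive $\infty$-categories of height at most $n$. These are automatically $\infty$-semiadditive \cite[\S3.2]{Height}, although we will not use this. The unit of $\M_n$ corepresents the functor $X\mapsto X(\ast)$, so it is the free object on one generator.

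The next lemma is a case of \cite[Proposition 3.2.3]{Height}. We include the short proof.

\begin{lem}\label{l:acyclic}
For $X\in\M_n$ and $V\in\V$, the diagonal map $X(\ast)\to X(\ast)^{B^{n+1}V}$ is an equivalence.
\end{lem}
\begin{proof}
Let $G=B^nV$, a group object of $\cS_n$. Its cardinality is a product of elements $x_p$, so it is invertible on $X$. The map of bar constructions $G^{\bullet+1}\to G^\bullet$ which realizes to $\ast\to BG$ is a Cartesian natural transformation, and is levelwise a trivial $G$-bundle. Restriction and transfer therefore give cosimplicial maps
$$X(G^\bullet)\lrar X(G^{\bullet+1})\lrar X(G^\bullet)$$
whose composite is levelwise $|G|$. Totalizing, we see that evaluation $X(\ast)^{BG}\to X(\ast)$ at the base point has a left inverse. The diagonal map is a right inverse.
\end{proof}

\subsection{Gerbes}\label{s:gerbes}

A map in $\cS_n$ is a \textbf{gerbe} if each of its fibers is of the form $B^nG$. Here $G$ may be trivial, and it is abelian unless $n=1$. Gerbes are closed under composition, pullback and products. By relative Postnikov truncation, every map in $\cS_n$ factors uniquely as a gerbe followed by an $(n-1)$-truncated map.

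Let $\G\subseteq\cS_n$ be the full subcategory on the spaces $B^nG$. The source of a gerbe with target in $\G$ lies in $\G$. A map $Y\to A$ in $\G$ is a gerbe if and only if it is surjective on $\pi_n$, and we then call the kernel its \textbf{band}. We put
$$\C=\Span(\G,\text{gerbes}),\qquad\C^+=\Span(\cS_n,\text{gerbes}),$$
so that $\C$ is a full subcategory of $\C^+$.

\begin{lem}\label{l:extend}
Restriction is an equivalence from Segal presheaves on $\C^+$ to Segal presheaves on $\C$.
\end{lem}
\begin{proof}
For $A\in\cS_n$ let $h_A$ be the presheaf $\Map(-,A)$ on $\G$. By Lemma~\ref{l:kan}, its left Kan extension to $\C$ is $\Map_{\C^+}(-,A)|_\C$, naturally in $A$. If $X$ is a Segal presheaf on $\C$, the value at $A$ of its right Kan extension to $\C^+$ is therefore
$$\Map(h_A,X|_\G)\simeq X(\ast)^A,$$
by \eqref{e:segal}. So right Kan extension preserves Segal presheaves. The unit and counit of the resulting adjunction are equivalences at the point, and hence are equivalences.
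\end{proof}

\begin{lem}\label{l:quotient}
Let $Y\in\G$ and let $N\subseteq\pi_nY$ be a normal subgroup. There is a gerbe $Y\to Y/N$ with band $N$ such that, for every $Z\in\G$, the map $\Map(Y/N,Z)\to\Map(Y,Z)$ is the inclusion of the components of maps which kill $N$.
\end{lem}
\begin{proof}
Attach $(n+1)$-cells to $Y$ along the elements of $N$ and take the $n$-truncation. Since $Z$ is $n$-truncated, the space of null-homotopies of a map $S^n\to Z$ is empty or contractible.
\end{proof}

A gerbe $Z\to A$ in $\G$ is \textbf{elementary} if its band belongs to $\V$ and is central in $\pi_nZ$. Elementary gerbes are stable under pullback. Those over $A$ whose band is identified with $V$ are the principal $B^nV$-fibrations, and they form the space $\Map(A,B^{n+1}V)$.

\begin{lem}\label{l:frattini}
Let $Y\to A$ be a gerbe in $\G$ with band $G\neq1$. There is a proper subgroup $\Phi\subset G$, normal in $\pi_nY$, such that $Y/\Phi\to A$ is elementary and every gerbe $Y\to Z$ over $A$ with $Z\to A$ elementary factors uniquely through $Y/\Phi$.
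\end{lem}
\begin{proof}
For $n\geq2$ take the Frattini subgroup of the finite abelian group $G$. For $n=1$ take $\Phi=G^p[\pi_1Y,G]$, which is proper because $\pi_1Y$ is a $p$-group. In both cases $\Phi$ is the smallest subgroup of $G$, normal in $\pi_nY$, for which $G/\Phi$ is central and belongs to $\V$. Now apply Lemma~\ref{l:quotient}.
\end{proof}

\begin{lem}\label{l:null}
For $A\in\G$ the diagonal map $\bK\to\bK^A$ is an equivalence.
\end{lem}
\begin{proof}
As $\bK$ is an infinite loop space, it suffices to show that the space of maps from the reduced suspension spectrum $\Sigma^\infty A$ to $E=\bigoplus_{p\in P}K(\FF_p)$ is contractible. This space depends only on $\tau_{\geq1}E$.

By \cite{Q72} the groups $K_i(\FF_p)$ with $i>0$ are finite of order prime to $p$. This settles the $p$-typical case.

For the integral case we use the spectrum-level form of Quillen's theorem \cite[Chapter VIII]{May}: at a prime $q\neq p$, the completion $K(\FF_p)^\wedge_q$ is the connective cover of the fiber of $\psi^p-1$ on $KU^\wedge_q$. Hence $K(\FF_p)\to L_{KU}K(\FF_p)$ is an isomorphism on homotopy groups in positive degrees. Since $L_{KU}$ commutes with sums \cite{Bou}, the same holds for $E$. Finally $\Sigma^\infty A$ is $KU$-acyclic when $n\geq2$, by \cite{AH}.
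\end{proof}

\section{Gerbes and algebraic $K$-theory}

In this section we identify the classifying space of $\C$, and show that the path space of this classifying space is free with respect to monoids of height at most $n$ (Proposition~\ref{p:free}).

\subsection{Weighted $\infty$-categories}

\begin{define}
A \textbf{weighted $\infty$-category} is a small $\infty$-category $\D$ with a base object $\ast$ and a functor $w:\D\to B\NN$, such that the wide subcategory $\D_0$ of morphisms of weight zero is weakly contractible. Here $B\NN$ is the category with one object and endomorphism monoid $\NN$. A presheaf on $\D$ is \textbf{invariant} if it inverts the morphisms of $\D_0$.
\end{define}

\begin{examples}\label{e:weighted}\
\begin{enumerate}
\item The $\infty$-category $\C$, where the weight of $A\leftarrow Y\to C$ is $\ell$ of the band of $Y\to A$. Here $\C_0=\G$, and the base object $\ast$ is terminal in it.
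\item The category $Q\V$, where the weight of $U\twoheadleftarrow T\hookrightarrow W$ is $\ell$ of the kernel of $T\to U$. The morphisms of weight zero are the injections, and the base object $0$ is initial for them.
\end{enumerate}
The functor $V\mapsto B^nV$ takes surjections to gerbes and preserves pullbacks along surjections. It thus induces a weight-preserving functor $\varphi:Q\V\to\C$.
\end{examples}

Let $\widetilde\D$ be the $\infty$-category whose objects are pairs $(A,k)$ with $A\in\D$ and $k\in\NN$, and whose morphisms $(A,k)\to(C,l)$ are the morphisms $A\to C$ of weight $k-l$. The projection $\pi:\widetilde\D\to\D$ is the right fibration classified by the presheaf $\NN$, on which a morphism acts by adding its weight. We call a presheaf $M$ on $\widetilde\D$ a \textbf{graded presheaf}. It is the same as a presheaf $\pi_!M=\coprod_kM_k$ on $\D$ with a map to $\NN$.

Each \textbf{level} $M_k$ is a presheaf on $\D_0$. For $k\geq1$, let $L_kM$ be the $k$-th level of the left Kan extension of the restriction of $M$ to the levels below $k$. It comes with a map $L_kM\to M_k$, and
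\begin{equation}\label{e:latch}
L_kM(A)=\colim_{f:A\to C,\ 1\leq w(f)\leq k}M_{k-w(f)}(C),
\end{equation}
where the colimit is over the opposite of the indicated full subcategory of $\D_{A/}$.

Let $q:\D\to\D[\D_0^{-1}]$ be the localization. All objects of its target are equivalent. The presheaf
$$M^\D=\Map(q(-),q(\ast))$$
is invariant and is graded by weight. It corepresents $X\mapsto X(\ast)$ on invariant presheaves. Its levels are constant presheaves, because $\D_0$ is weakly contractible.

\begin{lem}\label{l:cells}
Let $M=M^\D$.
\begin{enumerate}
\item The presheaf $M_0$ is terminal. For $k\geq1$ the map $L_kM\to M_k$ induces an equivalence $\colim L_kM\to\colim M_k\simeq M_k(\ast)$, the colimits being taken over $\D_0^{\op}$.
\item Let $X$ be a presheaf on $\D$ such that $\Map(M_k,X|_{\D_0})\to\Map(L_kM,X|_{\D_0})$ is an equivalence for all $k\geq1$. Then $\Map(M,X)\to\lim_{\D_0^{\op}}X$ is an equivalence.
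\end{enumerate}
\end{lem}
\begin{proof}
We build a graded presheaf $M'$ with both properties and then identify it with $M$. Let $i_k:\D_0\to\widetilde\D$ be the inclusion of level $k$. For a presheaf $F$ on $\D_0$, the graded presheaf $(i_k)_!F$ is empty below level $k$ and equals $F$ at level $k$. Write $cF$ for the constant presheaf with value $\colim F$.

Let $M^{(0)}$ be $(i_0)_!$ of the terminal presheaf. Given $M^{(k-1)}$, put $F_k=i_k^*M^{(k-1)}$ and
$$M^{(k)}=M^{(k-1)}\amalg_{(i_k)_!F_k}(i_k)_!cF_k .$$
Let $M'=\colim_kM^{(k)}$. Passing from $M^{(k-1)}$ to $M^{(k)}$ does not change the levels below $k$, and replaces level $k$ by $cF_k$. Also $M^{(k-1)}$ is left Kan extended from the levels below $k$. Hence $L_kM'=F_k$ and $M'_k=cF_k$, which is (1) for $M'$.

Mapping the defining pushouts into $\pi^*X$ gives (2) for $M'$, since $\Map(M^{(0)},\pi^*X)=\lim_{\D_0^{\op}}X$.

The presheaf $\pi_!M'$ is invariant. If $X$ is invariant then $X|_{\D_0}$ is constant, so the hypothesis of (2) holds and $\Map(\pi_!M',X)\simeq X(\ast)$. Thus $\pi_!M'\simeq M$. This equivalence respects the gradings, because $\NN$ is itself an invariant presheaf and both generators have weight zero.
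\end{proof}

\subsection{D\'evissage for gerbes}

From now on $M=M^\C$. For $k\geq1$ let $\Epi_k$ be the category of groups $V\in\V$ with $1\leq\ell(V)\leq k$ and surjections between them. The spans $\ast\leftarrow B^nV=B^nV$ provide the first of the maps
\begin{equation}\label{e:two}
\colim_{V\in\Epi_k}M_{k-\ell(V)}(B^nV)\stackrel{\alpha}{\lrar}L_kM(\ast)\stackrel{\beta}{\lrar}\colim L_kM .
\end{equation}

\begin{prop}\label{p:latch}
The composite $\beta\alpha$ is an equivalence. The map $\beta$ is a colimit of maps each of which is equivalent to a projection $B^{n+1}V\times T\to T$, with $V\in\V$ and $T$ a space.
\end{prop}
\begin{proof}
We will use several times that the left Kan extension of a presheaf along a Cartesian fibration is computed by taking colimits over the opposites of the fibers.

\emph{Step 1: the indexing $\infty$-category.} Let $\A$ be the $\infty$-category whose objects are the arrows $f:A\to C$ of $\C$ with $1\leq w(f)\leq k$, and whose morphisms are the commutative squares in which the arrow between the sources has weight zero. This is the comma $\infty$-category of level $k$ over the lower levels of $\widetilde\C$. The source functor $s:\A\to\G$ is a Cartesian fibration. The formula $\mu(f)=M_{k-w(f)}(C)$ defines a presheaf on $\A$, and $L_kM=s_!\mu$.

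For a gerbe $Z\to A$ write $e_Z$ for the arrow $A\leftarrow Z=Z$. Let $Z'\to A'$ be a gerbe and let $f=(A\leftarrow Y\to C)$. The composite of $e_{Z'}$ with a span $Z'\leftarrow T\to C$ is $A'\leftarrow T\to C$. The composite of a map $g:A'\to A$ with $f$ is $A'\leftarrow A'\times_AY\to C$. It follows that
\begin{equation}\label{e:maps}
\Map_\A(e_{Z'},f)\simeq\big\{g:A'\to A,\ \text{a gerbe }A'\times_AY\to Z'\text{ over }A'\big\}.
\end{equation}

\emph{Step 2: reduction to elementary gerbes.} Let $\E\subseteq\A$ be the full subcategory on the arrows $e_Z$ with $Z\to A$ elementary. By \eqref{e:maps}, the functor $s|_\E:\E\to\G$ is a Cartesian fibration, with Cartesian lifts given by pulling back gerbes.

By \eqref{e:maps} and Lemma~\ref{l:frattini}, the inclusion of fibers $\E_A\subseteq\A_A$ has a right adjoint, which sends $A\leftarrow Y\to C$ to $e_{Y/\Phi}$. Note that the weight of $e_{Y/\Phi}$ is still positive. Hence $\E_A^{\op}\to\A_A^{\op}$ is cofinal for each $A$, and the natural map $(s|_\E)_!(\mu|_\E)\to s_!\mu$ is an equivalence. We conclude that $\beta$ is the map
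$$\colim_{\E_\ast^{\op}}\mu\lrar\colim_{\E^{\op}}\mu .$$

\emph{Step 3: fibering over the band.} By \eqref{e:maps}, a morphism $e_{Z'}\to e_Z$ in $\E$ induces a surjection from the band of $Z$ to the band of $Z'$. This defines a functor $v:\E\to\Epi_k^{\op}$. It is a Cartesian fibration: if $Z\to A$ has band $V$ and $N\subset V$ is a proper subgroup, then \eqref{e:maps} and Lemma~\ref{l:quotient} show that $e_{Z/N}\to e_Z$ is a Cartesian lift of $V\to V/N$. These lifts do not change $A$, so $v|_{\E_\ast}$ is also a Cartesian fibration.

A gerbe with trivial band is an equivalence. The fiber of $v$ over $V$ is therefore the $\infty$-category $\G_{/B^{n+1}V}$ of objects of $\G$ with a map to $B^{n+1}V$. The fiber of $v|_{\E_\ast}$ is the space $\Map(\ast,B^{n+1}V)=B^{n+1}V$.

The $\infty$-category $\G_{/B^{n+1}V}$ is nonempty. It has binary products, because $A\times_{B^{n+1}V}A'$ is a gerbe over $A\times A'$. So it is weakly contractible. A morphism $e_{Z'}\to e_Z$ in it induces a morphism $Z'\to Z$ of weight zero, and $M$ is invariant. Thus $\mu$ is constant on this fiber, with value $m(V)=M_{k-\ell(V)}(B^nV)$.

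The map $\alpha$ is induced by the section $V\mapsto e_{B^nV}$ of $v|_{\E_\ast}$. Taking left Kan extensions to $\Epi_k^{\op}$, we find that \eqref{e:two} is the colimit over $V\in\Epi_k$ of diagrams equivalent to
$$m(V)\lrar B^{n+1}V\times m(V)\lrar m(V).$$
The first map is the inclusion of the base point and the second is the projection. Both claims follow.
\end{proof}

\begin{prop}\label{p:K}
The functor $\varphi$ induces an equivalence $BQ\V\to B\C$. In particular $\Omega B\C\simeq\bK$. Furthermore, the monoid $\pi_0M(\ast)=\pi_0\End(q(\ast))$ is generated by the classes of the spans $\xi_p$ with $p\in P$.
\end{prop}
\begin{proof}
Write $M'=M^{Q\V}$. The functor $\varphi$ induces a map of graded presheaves $M'\to\varphi^*M$. We show by induction on $k$ that it is an equivalence at level $k$. As both sides are invariant, it suffices to check this at the base object. For $k=0$ both sides are contractible. For $k\geq1$ consider the commutative square
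$$\begin{CD}
\colim_{V\in\Epi_k}M'_{k-\ell(V)}(V)@>>>M'_k(0)\\
@VVV @VVV\\
\colim_{V\in\Epi_k}M_{k-\ell(V)}(B^nV)@>>>M_k(\ast).
\end{CD}$$
The left map is an equivalence by induction. The bottom map is an equivalence by Lemma~\ref{l:cells}(1) and Proposition~\ref{p:latch}.

For the top map, note that $\colim L_kM'=L_kM'(0)$, since $0$ is initial in $(Q\V)_0$. Among the arrows $0\twoheadleftarrow T\hookrightarrow W$ indexing \eqref{e:latch}, those with $T=W$ span a copy of $\Epi_k^{\op}$. Its inclusion has a right adjoint, given by replacing $W$ with $T$. So the upper left corner is $L_kM'(0)$, and the top map is an equivalence by Lemma~\ref{l:cells}(1). This completes the induction.

It follows that $\varphi$ becomes an equivalence after inverting the morphisms of weight zero, and hence on classifying spaces.

Every $V\in\Epi_k$ surjects onto some $C_p$. By the bottom map of the square, every component of $M_k(\ast)$ is then the transfer of a component of some $M_{k-1}(B^nC_p)$. Restriction $M_{k-1}(\ast)\to M_{k-1}(B^nC_p)$ is an equivalence, so this component is obtained by applying $\xi_p$ to a component of $M_{k-1}(\ast)$. The last claim follows by induction.
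\end{proof}

Let $\uK$ be the presheaf on $\C$ which sends $A$ to the space of paths from $A$ to $\ast$ in $B\C$. It inverts every morphism of $\C$, and $\uK(\ast)\simeq\bK$. Its restriction to $\G$ is constant, so it is Segal by Lemma~\ref{l:null}.

\begin{prop}\label{p:free}
For every $X\in\M_n$, evaluation at the constant path is an equivalence
$$\Map(\uK,X|_\C)\stackrel{\simeq}{\lrar}X(\ast).$$
\end{prop}
\begin{proof}
Write $X$ also for $X|_\C$. By \eqref{e:segal} and Lemma~\ref{l:cells}(1), the map $\Map(M_k,X|_\G)\to\Map(L_kM,X|_\G)$ is obtained by mapping $\beta$ into the space $X(\ast)$. It is an equivalence by Proposition~\ref{p:latch} and Lemma~\ref{l:acyclic}. Lemma~\ref{l:cells}(2) now gives
$$\Map(M,X)\simeq\lim_{\G^{\op}}X\simeq X(\ast).$$

Let $q_*X$ be the right Kan extension of $X$ to $\C[\C_0^{-1}]$. Its value at the base object is $\Map(M,X)$, so we have shown that the counit $q^*q_*X\to X$ is an equivalence at the point. Each $\xi_p$ acts invertibly on $X(\ast)$, and therefore on $q_*X(\ast)$. By Proposition~\ref{p:K}, the presheaf $q_*X$ inverts every morphism.

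Let $r:\C[\C_0^{-1}]\to B\C$ be the canonical functor, so that $r^*$ is fully faithful and $q_*X$ lies in its image. We have $\uK=q^*r^*y$, where $y$ is the presheaf on $B\C$ represented by $\ast$. Hence
$$\Map(\uK,X)\simeq\Map(r^*y,q_*X)\simeq q_*X(\ast)\simeq X(\ast).\qedhere$$
\end{proof}

\section{The universal property of decorated spans}

In this section we prove Theorem~\ref{t:intro-1}. Let $s:\Span(\cS_n)\to\M_n$ be the Yoneda embedding followed by the localization. The object $s(A)$ corepresents $X\mapsto X(A)$, so $s$ is a Segal functor. We define $\Span^{\bK}_n\subseteq\M_n$ to be the essential image of $s$, taken as a full subcategory. A functor or presheaf on $\Span^{\bK}_n$ is called Segal if its composite with $s$ is.

\begin{thm}\label{t:main}\
\begin{enumerate}
\item The unit $R=s(\ast)$ of $\M_n$ is given by
$$R(A)\simeq\big\{\text{an $(n-1)$-truncated map }Z\to A\text{ in }\cS_n,\ \text{a map }Z\to\bK\big\}.$$
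Restrictions are given by pullback, and transfers along $(n-1)$-truncated maps by composition.
\item The space of maps from $s(A)$ to $s(B)$ is $R(A\times B)$.
\item For every $n$-semiadditive $\infty$-category $\D$ of height at most $n$, evaluation at the point is an equivalence $\Fun^{\Seg}(\Span^{\bK}_n,\D)\to\D$.
\end{enumerate}
\end{thm}

We first build the presheaf in (1), and identify it with the unit afterwards.

\begin{const}\label{c:R}
Let $\uK^+$ be the Segal presheaf on $\C^+$ which extends $\uK$ (Lemma~\ref{l:extend}). Its restriction to $\cS_n$ is $\Map(-,\bK)$. Let $j:\C^+\to\Span(\cS_n)$ be the inclusion, and put $R'=j_!\uK^+$.
\end{const}

\begin{lem}\label{l:R}
The presheaf $R'$ has the description given in Theorem~\ref{t:main}(1), and it belongs to $\M_n$.
\end{lem}
\begin{proof}
Let $\N\subseteq\cS_n$ consist of the $(n-1)$-truncated maps, and let $j':\cS_n\to\Span(\cS_n,\N)$ be the inclusion. Let $H$ be the presheaf on $\Span(\cS_n,\N)$ of diagrams $A\leftarrow Z\to\bK$ with left leg in $\N$. Formally, $H$ is represented by $\bK$ in the $\infty$-category of spans of arbitrary spaces whose left legs have fibers in $\cS_{n-1}$. We have canonical maps
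$$H\longleftarrow j'_!\Map(-,\bK)\lrar R'|_{\Span(\cS_n,\N)}.$$
Apply Lemma~\ref{l:kan} to $j'$, and also to $j$ with the factorization of \S\ref{s:gerbes}. All three presheaves then have value $\colim_{Z\to A}\Map(Z,\bK)$ at $A$, and the two maps are equivalences. This gives the description of $R'$.

By straightening, $H(A)$ is the space of maps from $A$ to
$$H(\ast)=\coprod_{[Z]}\Map(Z,\bK)_{h\Aut(Z)},$$
where $Z$ runs over the equivalence classes in $\cS_{n-1}$. So $R'$ is Segal.

Multiplication by $\xi_p$ is also a natural endomorphism of the identity of $\C^+$, and it is compatible with $j$. Hence $x_p$ acts on $\uK^+$, and the functor $j_!$ takes this action to the action of $x_p$ on $R'$. The action on $\uK^+$ is a map of Segal presheaves which is invertible at the point, since $\uK$ inverts $\xi_p$. It is therefore invertible, and so is its image under $j_!$.
\end{proof}

\begin{lem}\label{l:presheaves}
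Let $\Seg(\Span^{\bK}_n)$ be the $\infty$-category of Segal presheaves on $\Span^{\bK}_n$. Then $s^*:\Seg(\Span^{\bK}_n)\to\M_n$ is an equivalence.
\end{lem}
\begin{proof}
The source is an accessible localization of the $\infty$-category of presheaves, and it contains the image of the Yoneda embedding $y$. The functor $s^*$ lands in $\M_n$ because $s$ inverts $x_p$, and it has a left adjoint $\lambda$.

The restricted Yoneda functor $\nu:\M_n\to\Seg(\Span^{\bK}_n)$ has a left adjoint $\rho$, and $\rho y$ is the inclusion of $\Span^{\bK}_n$. Since $s^*\nu$ is the identity, so is $\rho\lambda$.

The object $\lambda s(A)$ corepresents evaluation at $s(A)$, so it is representable. Hence the restriction of $\lambda$ to $\Span^{\bK}_n$ has the form $y\theta$ for an endofunctor $\theta$. Applying $\rho$ shows that $\theta$ is the identity. Thus $\lambda\rho y\simeq y$. As $\lambda\rho$ preserves colimits, it is the identity too.
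\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For $X\in\M_n$, Lemma~\ref{l:extend} and Proposition~\ref{p:free} give natural equivalences
$$\Map(R',X)\simeq\Map(\uK^+,X|_{\C^+})\simeq\Map(\uK,X|_\C)\simeq X(\ast).$$
By Lemma~\ref{l:R} we conclude that $R'$ is the unit of $\M_n$, which proves (1).

Since $\CMon_n$ is $n$-semiadditive, the colimit in $\CMon_n$ of the constant $B$-indexed diagram on $R$ is the limit $R^B$. This object lies in $\M_n$, so it is $s(B)$. Then $\Map(s(A),s(B))\simeq R(A)^B\simeq R(A\times B)$, which proves (2).

For (3), send a functor $F$ to the functor $d\mapsto\Map_\D(F(-),d)$. As $\D$ has $\cS_n$-indexed colimits, this identifies $\Fun^{\Seg}(\Span^{\bK}_n,\D)^{\op}$ with the $\infty$-category of those functors $\D\to\Seg(\Span^{\bK}_n)$ whose composite with evaluation at the point is corepresentable. In the same way it identifies $\Fun^{\Seg}(\Span(\cS_n),\D)^{\op}$ with the analogous $\infty$-category of functors $\D\to\CMon_n$. The latter functors land in $\M_n$, because $\D$ has height at most $n$. By Lemma~\ref{l:presheaves}, restriction along $s$ is therefore an equivalence
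$$\Fun^{\Seg}(\Span^{\bK}_n,\D)\stackrel{\simeq}{\lrar}\Fun^{\Seg}(\Span(\cS_n),\D).$$
The target is $\D$ by Theorem~\ref{t:harpaz}(1).
\end{proof}

\section{Applications}

From now on we are in the $p$-typical case, and we write $x=x_p$. The group $\pi_0\bK=K_0(\FF_p)$ is infinite cyclic. By Proposition~\ref{p:K} it is generated by the class of $\xi_p$, and its identification with $\ZZ$ is given by the weight.

\subsection{Relations between cardinalities}

The product formula of \cite[Theorem A]{Height} gives identities between cardinalities at height at most $n$. We can now list all such identities for connected spaces.

\begin{cor}
Two connected spaces $Y,Y'\in\cS_n$ have the same cardinality on all objects of all $n$-semiadditive $\infty$-categories of height at most $n$ if and only if $\tau_{\leq n-1}Y\simeq\tau_{\leq n-1}Y'$ and the groups $\pi_nY$ and $\pi_nY'$ have the same order.
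\end{cor}
\begin{proof}
By Theorem~\ref{t:main}(3), the first condition says that $|Y|=|Y'|$ in $\pi_0R(\ast)$. For connected $Z\in\cS_{n-1}$ we have $\pi_0\Map(Z,\bK)=\ZZ$, since the higher homotopy groups of $\bK$ have order prime to $p$. So the components of $R(\ast)$ with connected $Z$ correspond to pairs $([Z],k)$ with $k\in\ZZ$.

Factor $Y\to\ast$ through the gerbe $Y\to Z=\tau_{\leq n-1}Y$. By Construction~\ref{c:R}, the class $|Y|$ is given by $Z$ together with the transfer, along this gerbe, of the constant map $Y\to\bK$ at the base point. Restricting to a point of $Z$, we see that this transfer lands in the component $\ell(\pi_nY)$. Thus $|Y|=([Z],\ell(\pi_nY))$.
\end{proof}

\subsection{The sphere of height one}

We now take $n=1$ and prove Theorem~\ref{t:intro-2}. By \cite[Proposition 2.12 and Example 2.14]{Sphere}, $\ts_1$ is the $\infty$-category of Segal presheaves of spectra $N$ on $\Span(\cS_1)$ such that $N(\ast)$ is $p$-complete and $x$ is invertible on it. Its unit corepresents the functor $N\mapsto N(\ast)$.

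For a connected $A=BG\in\cS_1$, let $\Cov(A)$ be the groupoid of connected finite covers of $A$. The groupoid of all finite covers is the free $\EE_\infty$-monoid on $\Cov(A)$. Let $U(A)$ be its group completion, and define $U(A)$ in the same way for disconnected $A$. By the Barratt--Priddy--Quillen theorem \cite{Seg},
$$U(BG)\simeq\Sigma^\infty_+\Cov(BG)\simeq\bigoplus_{(H)}\Sigma^\infty_+BW_GH,$$
where $H$ runs over conjugacy classes of subgroups and $W_GH$ is the Weyl group. The \textbf{Segal conjecture}, proved by Carlsson \cite{Car} (see \cite{MM} for this $p$-adic form), states that the map
\begin{equation}\label{e:carlsson}
U(A)^\wedge_p\lrar(\Sph_p)^A
\end{equation}
given by restriction to the points of $A$ is an equivalence for all $A\in\cS_1$.

\begin{define}
A $p$-complete spectrum $X$ is \textbf{tame} if the assembly map $X\otimes(\Sph_p)^A\to X^A$ is a $p$-adic equivalence for every $A\in\cS_1$.
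\end{define}

The $p$-completion of a finite spectrum is tame. Subramanian \cite{Sub} proves that a bounded below $p$-complete spectrum is tame whenever its mod $p$ homology is complete for the augmentation ideal of the Steenrod algebra. We need only the following special case, for which there is a direct argument.

\begin{lem}\label{l:tame}
For any set $I$ the spectrum $(\bigoplus_I\Sph)^\wedge_p$ is tame.
\end{lem}
\begin{proof}
We may take $A=BG$, with finite skeleta $A^r$, and work mod $p$. For each $k$ the groups $\pi_k((\Sph/p)^{A^r})$ form a tower of finite groups. Its limit is $\pi_k((\Sph/p)^A)$, which is finite by \eqref{e:carlsson}. A tower of finite groups with finite limit is pro-isomorphic to the constant tower on its limit, and this property is preserved by the sum of $I$ copies. Since $(\bigoplus_I\Sph/p)^{A^r}\simeq\bigoplus_I(\Sph/p)^{A^r}$, the Milnor sequence gives $\bigoplus_I(\Sph/p)^A\simeq(\bigoplus_I\Sph/p)^A$.
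\end{proof}

The presheaf $R$ takes finite disjoint unions to products, so it lifts canonically to $\EE_\infty$-monoids. By Theorem~\ref{t:main}(1), $R(A)$ is the space of finite covers $Z\to A$ with a map $Z\to\bK$, and its addition is disjoint union. Let $T$ be the presheaf of spectra
$$T(A)=(R(A)^{\gp})^\wedge_p .$$

\begin{prop}\label{p:unit}
The presheaf $T$ is the unit of $\ts_1$. For $A\in\cS_1$ we have $T(A)\simeq(\bigoplus_\ZZ U(A))^\wedge_p$.
\end{prop}
\begin{proof}
Choose a point in each component of $\bK$, giving a map $\ZZ\to\bK$. Let $R_\ZZ(A)$ be the $\EE_\infty$-monoid of finite covers $Z\to A$ with a map $Z\to\ZZ$. We obtain a map $R_\ZZ\to R$ of presheaves of $\EE_\infty$-monoids on $\cS_1$.

For connected $A$, Lemma~\ref{l:null} shows that $R_\ZZ(A)\to R(A)$ is the map of free $\EE_\infty$-monoids induced by $\Cov(A)\times\ZZ\to\Cov(A)\times\bK$. The components of $\bK$ have the $\FF_p$-homology of a point. So this map becomes a $p$-adic equivalence after group completion. Since $R_\ZZ(A)^{\gp}=\bigoplus_\ZZ U(A)$ naturally in $A$, we obtain the formula for $T(A)$, compatibly with restrictions.

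By \eqref{e:carlsson} and Lemma~\ref{l:tame}, the presheaf $T$ is Segal. The endomorphism $x$ is invertible on $T$ because it is invertible on $R$. Hence $T\in\ts_1$.

For $N\in\ts_1$ the presheaf $\Omega^\infty N$ lies in $\M_1$. Therefore
$$\Map(T,N)\simeq\Map(R,\Omega^\infty N)\simeq\Omega^\infty N(\ast),$$
and $T$ is the unit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:intro-2}]
It remains to determine the multiplication on $T(\ast)=\End(\one_{\ts_1})$. As $\ts_1$ is an algebra over the idempotent algebra $\M_1$, there is a symmetric monoidal left adjoint $\M_1\to\ts_1$. Its right adjoint preserves limits and is given by $\Omega^\infty$ on underlying objects. By Theorem~\ref{t:harpaz}(2) it is the pointwise $\Omega^\infty$. The induced map on endomorphisms of the units is thus the canonical map
$$R(\ast)\lrar\Omega^\infty T(\ast),$$
which is consequently a map of $\EE_\infty$-monoids for the multiplicative structures.

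Additively, $R(\ast)=\coprod_r(\bK^r)_{h\Sigma_r}$. The inclusion $\bK\subseteq R(\ast)$ of the summand $r=1$ is the unit map $\uK^+(\ast)\to R(\ast)$ of Construction~\ref{c:R}. It commutes with $x$, which translates $\pi_0\bK$ by a generator. So the components of $\bK$ are exactly the powers $x^k\in\pi_0R(\ast)$ with $k\in\ZZ$, and they are distinct.

In particular $\bK$ is a multiplicative $\EE_\infty$-submonoid of $R(\ast)$, with $\pi_0\bK$ the infinite cyclic group on $x$. We obtain maps of $\EE_\infty$-rings
$$\Sph[x^{\pm1}]=\Sigma^\infty_+\pi_0\bK\longleftarrow\Sigma^\infty_+\bK\lrar T(\ast).$$
The right map is a $p$-completion, since $\Sigma^\infty_+\bK=R(\ast)^{\gp}$. The left map is a $p$-adic equivalence, since the components of $\bK$ have the $\FF_p$-homology of a point.
\end{proof}

\begin{cor}
The ring $\End(\one_{\ts_1})$ is connective. Its $\pi_0$ is $\ZZ[x^{\pm1}]^\wedge_p$, and for $k>0$ its $\pi_k$ is $(\pi_k\Sph_p)[x^{\pm1}]$. For $A,B\in\cS_1$, the spectrum of maps from $\colim_A\one$ to $\colim_B\one$ in $\ts_1$ is $(U(A\times B)\otimes\Sph[x^{\pm1}])^\wedge_p$.
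\end{cor}
\begin{proof}
The first two statements follow from Theorem~\ref{t:intro-2}. By ambidexterity the mapping spectrum is $T(A\times B)$, which is given by Proposition~\ref{p:unit}.
\end{proof}

\begin{rem}\label{r:higher}
For $n\geq2$, the last step in the proof of Proposition~\ref{p:unit} shows that the unit of the universal $p$-complete stable $\infty$-category of height at most $n$ is the reflection of $(R^{\gp})^\wedge_p$ into Segal presheaves. Its value at the point before this reflection is the $p$-completion of $\bigoplus_{[Z]}\Sigma^\infty_+B\Aut(Z)\otimes\Sph[x^{\pm1}]$, where $Z$ runs over the connected spaces in $\cS_{n-1}$. Lemma~\ref{l:tame} does not apply to this sum, and we do not determine the reflection.
\end{rem}

\subsection{Higher commutative structures on finite spectra}\label{s:finite}

Let $E=\Sph[x^{\pm1}]^\wedge_p$. By Theorem~\ref{t:intro-2}, the underlying spectrum of an object of $\ts_1$ is a $p$-complete $E$-module. This is the same as a $p$-complete spectrum with an automorphism, and the automorphism is $|BC_p|$. For tame spectra there is no further structure.

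By an \textbf{$\infty$-commutative monoid structure} on a $p$-complete spectrum we mean a lift to the $\infty$-category $\CMon_\infty(\Sp_{(p)})$ of Segal presheaves of $p$-local spectra on spans of all $\pi$-finite spaces. This $\infty$-category contains $\ts_1$ as the full subcategory of objects with $p$-complete underlying spectrum on which $|BC_p|$ is invertible \cite[\S5.3]{Height}.

\begin{thm}\label{t:classify}\
\begin{enumerate}
\item The functor $N\mapsto(N(\ast),|BC_p|)$ is an equivalence from the $\infty$-category of $\infty$-commutative monoids with tame underlying spectrum to the $\infty$-category of tame spectra with an automorphism.
\item Let $B$ be an $\EE_\infty$-ring whose underlying spectrum is tame. The space of lifts of $B$ to a commutative algebra in $\CMon_\infty(\Sp_{(p)})$ is equivalent, via $|BC_p|$, to the space $\Map(\ZZ,\mathrm{gl}_1B)$ of strict units of $B$.
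\end{enumerate}
\end{thm}
\begin{proof}
We first prove both statements with $\ts_1$ in place of $\CMon_\infty(\Sp_{(p)})$. The functor $N\mapsto N(\ast)$, from $\ts_1$ to $p$-complete $E$-modules, is conservative and has a symmetric monoidal left adjoint $F$.

For a $p$-complete $E$-module $X$ consider the presheaf
$$T_X(A)=(T(A)\otimes_EX)^\wedge_p .$$
For $N\in\ts_1$ we have $\Map(T_X,N)\simeq\Map_E(X,N(\ast))$. By Lemma~\ref{l:tame} we have $T(A)\simeq E^A\simeq(E\otimes(\Sph_p)^A)^\wedge_p$ as $E$-modules. So the Segal map of $T_X$ is the completed assembly map of $X$.

If $X$ is tame, it follows that $T_X\in\ts_1$, so that $F(X)=T_X$ and the unit $X\to F(X)(\ast)$ is an equivalence. If $N(\ast)$ is tame, the counit $F(N(\ast))\to N$ is then an equivalence at the point, and hence an equivalence. This proves (1) for $\ts_1$.

The adjunction lifts to commutative algebras, with the same underlying unit and counit. Lifts of $B$ to $\ts_1$ therefore correspond to $\EE_\infty$-maps $E\to B$, and these are the strict units of $B$. This proves (2) for $\ts_1$.

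It remains to show that an $\infty$-commutative monoid $N$ with tame underlying spectrum $X$ lies in $\ts_1$. By what we have proved, $X$ underlies some object of $\ts_1$. Lemma~\ref{l:acyclic}, applied to all shifts of that object, shows that $X\to X^{B^2C_p}$ is an equivalence.

Consider the maps $i:\ast\to B^2C_p$ and $t:B^2C_p\to\ast$, and write $i_!,t_!$ for the transfers of $N$. We have just seen that $t^*$ is an equivalence, and its inverse is $i^*$. Base change gives $i^*i_!=|BC_p|$. Hence
$$|B^2C_p|\,|BC_p|=t_!t^*i^*i_!=t_!i_!=\mathrm{id}.$$
The two cardinalities commute, so $|BC_p|$ is invertible.
\end{proof}

\begin{cor}
Let $k$ be a perfect field of characteristic $p$, with ring of spherical Witt vectors $\Sph W(k)$. The lifts of $\Sph W(k)$ to a commutative algebra in $\CMon_\infty(\Sp_{(p)})$ form the discrete set $k^\times$, a lift being determined by $|BC_p|$ mod $p$. In particular $\Sph_p$ has exactly $p-1$ such lifts. For $a\neq1$, the lift attached to $a\in k^\times$ is sent to zero by the canonical functor $\ts_1\to\Sp_{T(1)}$.
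\end{cor}
\begin{proof}
The spectrum $\Sph W(k)$ is a $p$-completed sum of spheres, so it is tame. By Carmeli's theorem \cite{Strict}, its space of strict units is the discrete group $k^\times$ of multiplicative representatives. Now apply Theorem~\ref{t:classify}(2).

In the lift attached to $a\neq1$ the element $|BC_p|-1$ is a unit. In the $T(1)$-local sphere this element is nilpotent, by \cite[Theorem A]{CY}. The functor $\ts_1\to\Sp_{T(1)}$ is symmetric monoidal and preserves cardinalities, so it sends the lift to the zero ring.
\end{proof}

The lift of $\Sph_p$ attached to $a=1$ is the one constructed by Yuan, since $|BC_p|=1$ there \cite[\S3]{Sphere}.

\end{document}
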